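# The Capacity Region of the Two-User Gaussian Broadcast Channel with Feedback

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the capacity region of the two-user scalar Gaussian broadcast channel with noiseless feedback, for every power and every noise covariance, with private and common messages. For private messages it equals the outer bound of Ozarow and Leung (1984). This replaces the high-SNR sum-rate asymptote of Gastpar, Lapidoth, Steinberg and Wigger by an exact formula for the whole region. For independent noises of equal variance, it shows that linear-feedback codes fall strictly short of the sum capacity at every SNR. For any number of receivers, we also find the high-SNR sum capacity whenever the full-cooperation bound is finite, and the exact capacity region when the noise covariance has rank one.

## 1. Model and results

### 1.1 Model

Logarithms are natural. At time $t$, receiver $k\in\{1,\dots,K\}$, $K\ge2$, observes
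$$Y_{k,t}=X_t+Z_{k,t}.$$
The real noise vectors $(Z_{1,t},\dots,Z_{K,t})$ are i.i.d. centered Gaussian, with variances $\sigma_k^2>0$ and arbitrary correlations.

The messages $M_0,M_1,\dots,M_K$ are independent and uniform, with rates $R_0,R_1,\dots,R_K$. Receiver $k$ must decode $(M_0,M_k)$. The input $X_t$ is a function of the messages and of all receivers' past outputs, subject to $\frac1n\sum_{t=1}^n\mathsf E X_t^2\le P$, where $P>0$.

The capacity region is the closure of the set of rates achievable with vanishing error probability. The sum capacity $C_\Sigma$ is the maximum of $R_1+\dots+R_K$ over this region. With $R_0=0$, this is the model of [1].

Define the *cooperative noise variance*
$$N=\min\Big\{\operatorname{Var}\Big(\sum_k w_kZ_k\Big):\ \sum_kw_k=1\Big\}.$$
Let $Z_0=\sum_kw_kZ_k$ attain the minimum, and put $Y_0=\sum_kw_kY_k=X+Z_0$. By minimality, $Z_0$ is uncorrelated with, and hence independent of, the vector $(Z_k-Z_0)_k$. So if $N>0$, fully cooperating receivers have capacity $\frac12\log(1+P/N)$, with or without feedback.

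For $K=2$, both differences $Z_k-Z_0$ are multiples of $Z_1-Z_2$. Thus
$$Z_k=Z_0+d_kD,\qquad d_k^2=\sigma_k^2-N,\tag{1}$$
where $D$ is standard Gaussian and independent of $Z_0$. If $Z_1=Z_2$ almost surely, then $N=\sigma_1^2$, $d_1=d_2=0$, and $D$ is a dummy variable. Otherwise $d_1\ne d_2$ and
$$N=\frac{\sigma_1^2\sigma_2^2(1-\rho^2)}{\sigma_1^2+\sigma_2^2-2\rho\sigma_1\sigma_2},$$
where $\rho$ is the noise correlation. The channel is physically degraded exactly when $d_1d_2=0$.

### 1.2 Best previous results

* El Gamal [3] showed that feedback does not enlarge the capacity region of the physically degraded channel. Ozarow and Leung [2] showed that it can do so otherwise. They also obtained an outer bound by giving one receiver both outputs.
* Elia [4] and Ardestanizadeh, Minero and Franceschetti [5] improved the inner bound with linear-feedback codes. For two users with independent noises, Belhadj Amor, Steinberg and Wigger [6] determined the region achievable by all linear-feedback codes. Nonlinear schemes appear in [7–9], but [6] reports the linear schemes as the best known for this channel.
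* The main theorem of Gastpar, Lapidoth, Steinberg and Wigger [1] states that, for $K=2$ and $P\to\infty$,
$$C_\Sigma=\begin{cases}\frac12\log\frac PN+o(1),&N>0,\\[2pt] \frac12\log\frac P{\sigma_1^2}+\frac12\log\frac P{\sigma_2^2}+o(1),&N=0.\end{cases}\tag{2}$$
* For general $K$, the first line of (2) was proved in [5] for independent noises of equal variance. For rank-one covariance, [1] determined the prelog. It also achieved $R_k<\frac12\log^+(P/\sigma_k^2)$ when $P>K$ and no two noises coincide.

To my knowledge, the two-user capacity region was known only for physically degraded channels.

### 1.3 New results

**Theorem 1.** *Let $K=2$. For every $P>0$, $\sigma_1,\sigma_2>0$ and $\rho\in[-1,1]$, the feedback capacity region is the set of nonnegative triples $(R_0,R_1,R_2)$ satisfying*
$$\boxed{\,N\big(e^{2(R_0+R_1+R_2)}-1\big)+(\sigma_k^2-N)\big(e^{2(R_0+R_k)}-1\big)\le P,\qquad k=1,2.\,}\tag{3}$$

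For $R_0=0$, (3) is the Ozarow–Leung outer bound with its power-splitting parameters eliminated. The new part is achievability.

**Corollary 2.** *Let $K=2$ and $d_1d_2\neq0$. Then*
$$C_\Sigma=\tfrac12\log\Big(1+\frac Q{d_1^2}\Big)+\tfrac12\log\Big(1+\frac Q{d_2^2}\Big),$$
*where $Q$ is the positive solution of*
$$N\Big[\Big(1+\frac Q{d_1^2}\Big)\Big(1+\frac Q{d_2^2}\Big)-1\Big]+Q=P.\tag{4}$$
*In particular:*

*(a) If $N=0$, both users attain their single-user capacities simultaneously, at every $P$.*

*(b) If $N>0$, then as $P\to\infty$,*
$$C_\Sigma=\tfrac12\log\frac PN-\frac{|d_1d_2|}{2\sqrt{NP}}+O(1/P).$$

*(c) For independent unit-variance noises,*
$$C_\Sigma=\log\frac{\sqrt{9+8P}-1}{2}.$$
*This strictly exceeds the linear-feedback sum capacity for every $P>0$.*

For example, in case (c) with $P=1$, the best sum rate is $0.347$ nats without feedback and $0.393$ with linear feedback, while $C_\Sigma\approx0.446$.

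**Theorem 3.** *For every $K$ and every noise covariance with $N>0$, in particular every nonsingular one,*
$$0\le\tfrac12\log(1+P/N)-C_\Sigma=O(P^{-1/K})\qquad(P\to\infty).$$

**Theorem 4.** *Suppose the noise covariance has rank one, so that $Z_k=d_kD$ with $D$ standard Gaussian. For every $K$ and $P$, the feedback capacity region is the set of nonnegative rates satisfying*
$$R_0+\sum_{l:\,d_l=d_k}R_l\le\tfrac12\log(1+P/\sigma_k^2),\qquad k=1,\dots,K.$$

We do not determine the capacity region for $K\ge3$ with general covariance.

### 1.4 The idea

Take $K=2$, $R_0=0$ and $R_1=R_2=R$. Send the *sum* of the two messages to the fictitious receiver $Y_0$ with a Schalkwijk–Kailath code [10]. This costs power $N(e^{2R}-1)$. The estimator is linear and $Y_0=w_1Y_1+w_2Y_2$, so each real receiver can compute its own term of the estimate. The receivers therefore hold additive shares $u_1,u_2$ with
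$$u_1+u_2\approx M_1+M_2.$$

By feedback, the transmitter knows both shares. In the next block it broadcasts $u_1-M_1\approx M_2-u_2$, reduced modulo the message size. This one correction, of rate $R$, gives each receiver its own message.

Superposing the correction on the next block's feedback signal costs additional power $(e^{2R}-1)\big(N(e^{2R}-1)+\max_k\sigma_k^2\big)$. The total power is exactly the least $P$ allowed by (3).

Unequal rates need a second idea. The feedback signal then makes the outputs predictable from their past, which would waste rate. We recover that rate by running many copies of the feedback code and letting the broadcast index select rotations of these copies.

The telescoping noise cancellation and the use of filter zeros come from the linear-feedback literature [1, 4, 10]. Sending one update that helps both receivers goes back to Dueck [11]; see also [7, 8]. The proof of Theorem 4 uses Tuncel's method of decoding with side information [12].

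## 2. Converse for Theorem 1

This is the argument of [2, 3], written out to cover the common message and all correlations.

Take a sequence of codes with vanishing error probability. Put $U=(M_0,M_2)$ and $S_t=(U,Y_0^{t-1},D^{t-1})$. By (1), $S_t$ determines both receivers' past outputs. Hence $X_t$ is a function of $(M_1,S_t)$.

Suppose first that $N>0$, and let $h_t=h(Y_{0,t}\mid S_t)$. The variable $D_t$ is independent of $(M_1,S_t,Y_{0,t})$. Fano's inequality and the chain rule give
$$nR_1-o(n)\le I(M_1;Y_0^n,D^n\mid U)=\sum_{t=1}^n\Big(h_t-\tfrac12\log(2\pi eN)\Big).\tag{5}$$

We have $Y_{2,t}=Y_{0,t}+d_2D_t$, and the two summands are independent given $S_t$. The conditional entropy power inequality [13, Ch. 2] gives
$$h(Y_{2,t}\mid S_t)\ge\tfrac12\log\big(e^{2h_t}+2\pi e\,d_2^2\big).$$
The right side is convex and increasing in $h_t$. By Jensen's inequality and (5),
$$\frac1nh(Y_2^n\mid U)\ge\frac1n\sum_th(Y_{2,t}\mid S_t)\ge\tfrac12\log\big(2\pi e(Ne^{2R_1}+d_2^2)\big)-o(1).\tag{6}$$
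If $N=0$, then (6) holds directly, because $h(Y_{2,t}\mid S_t)\ge h(Z_{2,t})$.

The power constraint gives $h(Y_2^n)\le\frac n2\log\big(2\pi e(P+\sigma_2^2)\big)$. Applying Fano's inequality to $U$ and using (6), we obtain
$$e^{2(R_0+R_2)}\big(Ne^{2R_1}+d_2^2\big)\le P+N+d_2^2.$$
This is (3) for $k=2$. The case $k=1$ is symmetric. ∎

## 3. A code for one block

Sections 3 and 4 apply to every $K$. Write $Z_{k,t}=g_k\cdot W_t$, where the $W_t$ are i.i.d. standard Gaussian vectors in $\mathbb R^\nu$ and $g_1,\dots,g_K$ span $\mathbb R^\nu$. The transmitter learns $W_t$ from the feedback. The Euclidean norm is denoted $|\cdot|$, so $|g_k|^2=\sigma_k^2$.

A *filter* is a scalar- or vector-valued rational function $G(z)=\sum_{i\ge0}G[i]z^i$ with real coefficients and no pole in $|z|\le1$. Its coefficients decay geometrically. Its norm is given by
$$\|G\|^2=\sum_i|G[i]|^2=\frac1{2\pi}\int_0^{2\pi}|G(e^{\mathrm i\vartheta})|^2\,d\vartheta.$$
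Filters act by causal convolution on sequences that vanish at negative times.

Let $F$ be an $\mathbb R^\nu$-valued filter. A real number $z$ with $0<|z|<1$ is a *cancellation point of $F$ with weights* $w\in\mathbb R^K$ if
$$\sum_kw_k=1\qquad\text{and}\qquad\sum_kw_k\big(F(z)+g_k\big)=0.$$

We will use one geometric fact. If $y$ is uniform on the sphere of radius $a$ about the origin in $\mathbb R^m$, $m\ge2$, then for every $p\in\mathbb R^m$ and $b>0$,
$$\Pr\{|y-p|\le b\}\le(b/a)^{m-1}.\tag{7}$$
Indeed, the relevant part of the sphere lies on the boundary of the convex set $\{x:|x|\le a,\ |x-p|\le b\}$. This set lies in a ball of radius $b$, and surface area is monotone under inclusion of convex sets.

**Lemma 5.** *Let $F$ be an $\mathbb R^\nu$-valued filter with $F(0)=0$ and $\|F\|^2\le P$. Let $H$ be a scalar filter with $H(0)=1$, and put*
$$v_k=\|H(F+g_k)\|^2.$$
*Let $z_1,\dots,z_J$ be distinct cancellation points of $F$, with weights $(w_{jk})_k$. Fix rates satisfying*
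$$0<c<\min_k\tfrac12\log\frac{P+\sigma_k^2}{v_k},\qquad 0<s_j<-\log|z_j|.$$

*For large integers $T$, put $m=T^2$ and $n=mT$. There is a feedback code of length $n$ with a random codebook. Its input is an index $\omega\in\{1,\dots,\lfloor e^{nc}\rfloor\}$ and vectors $\theta_1,\dots,\theta_J\in[0,K]^m$. Receiver $k$ outputs an index $\hat\omega_k$ and vectors $\xi_{1k},\dots,\xi_{Jk}\in\mathbb R^m$. Uniformly over the inputs, the following hold.*

*(i) For every realization of the codebook, the expected energy is at most $nP+C_0m$, where $C_0$ is a constant.*

*(ii) With probability tending to $1$ as $T\to\infty$, taken over the codebook and the noise,*
$$\hat\omega_k=\omega\ \text{ for all }k,\qquad\Big\|\sum_kw_{jk}\xi_{jk}-\theta_j\Big\|_\infty\le e^{-Ts_j}\ \text{ for all }j.$$

**Proof.**

*Encoding.* Divide the block into slots $t=0,\dots,T-1$, each of $m$ channel uses. Let $\mathbf X_t,\mathbf Y_{k,t}\in\mathbb R^m$ be the input and outputs in slot $t$. Then
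$$\mathbf Y_{k,t}=\mathbf X_t+\mathbf W_tg_k,$$
where $\mathbf W_t$ is an $m\times\nu$ matrix of independent standard Gaussians.

The codebook consists of independent Haar-distributed orthogonal $m\times m$ matrices $O_t(\omega')$, one for each slot $t$ and each index $\omega'$.

Fix the input, and put $\widetilde{\mathbf W}_t=O_t(\omega)^{\mathsf T}\mathbf W_t$. For every realization of the codebook, these matrices have independent standard Gaussian entries.

Let $\Theta(z)=\sum_{t<J}\Theta_tz^t$ be the $\mathbb R^m$-valued polynomial with $\Theta(z_j)=\theta_j$ for all $j$. Set $\Theta_t=0$ for $t\ge J$. The entries of the $\Theta_t$ are bounded by a constant depending only on $K$ and the $z_j$.

Let $\boldsymbol\mu\in\mathbb R^m$ have all entries equal to $\sqrt{P-\|F\|^2}$. Transmit
$$\mathbf X_t=O_t(\omega)\Big(\boldsymbol\mu+\Theta_t+\sum_{i=1}^t\widetilde{\mathbf W}_{t-i}F[i]\Big).$$
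This uses feedback only from earlier slots. For every codebook,
$$\mathsf E|\mathbf X_t|^2\le|\boldsymbol\mu+\Theta_t|^2+m\|F\|^2.$$
The right side equals $mP$ for $t\ge J$ and is $O(m)$ for $t<J$. This proves (i).

*Decoding the index.* Choose $\varepsilon>0$ so that
$$c<\tfrac12\log\frac{P+\sigma_k^2-\varepsilon}{v_k+\varepsilon}\qquad\text{for all }k.\tag{8}$$
For each candidate $\omega'$, receiver $k$ computes
$$y_{k,t}(\omega')=O_t(\omega')^{\mathsf T}\mathbf Y_{k,t},\qquad p_{k,t}(\omega')=\boldsymbol\mu-\sum_{i=1}^tH[i]\big(y_{k,t-i}(\omega')-\boldsymbol\mu\big).$$
It accepts $\omega'$ if, for every $t$ with $\sqrt T\le t<T$,
$$|\mathbf Y_{k,t}|^2\ge m(P+\sigma_k^2-\varepsilon),\qquad|y_{k,t}(\omega')-p_{k,t}(\omega')|^2\le m(v_k+\varepsilon).\tag{9}$$
If exactly one index is accepted, that index is $\hat\omega_k$. Otherwise $\hat\omega_k=1$.

*The true index is accepted.* For the true index,
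$$y_{k,t}(\omega)=\boldsymbol\mu+\Theta_t+E_{k,t},\qquad E_{k,t}=\sum_{i=0}^t\widetilde{\mathbf W}_{t-i}\,(F+g_k)[i].\tag{10}$$
The $m$ entries of $E_{k,t}$ are i.i.d. centered Gaussians. As $t\to\infty$, their variance increases to $\|F+g_k\|^2=\|F\|^2+\sigma_k^2$. Therefore $\frac1m\mathsf E|\mathbf Y_{k,t}|^2\to P+\sigma_k^2$, uniformly over $t\ge\sqrt T$.

Since $H[0]=1$, we also have
$$y_{k,t}(\omega)-p_{k,t}(\omega)=(H*\Theta)_t+(H*E_k)_t.$$
The entries of the first term tend to zero, uniformly over $t\ge\sqrt T$. The entries of the second are i.i.d. centered Gaussians of variance at most $v_k$.

For the true index, each squared norm in (9) is thus a sum of $m$ independent terms of bounded variance. By Chebyshev's inequality, for large $T$ each condition fails with probability $O(1/m)$. So $\omega$ is rejected with probability $O(T/m)=O(1/T)$.

*False indices are rejected.* Let $\omega'\ne\omega$. The matrices $O_t(\omega')$ are independent of all channel outputs in the block. Condition on these outputs and on $O_0(\omega'),\dots,O_{t-1}(\omega')$. Then $p_{k,t}(\omega')$ is fixed, while $y_{k,t}(\omega')$ is uniform on the sphere of radius $|\mathbf Y_{k,t}|$. Applying (7) slot by slot gives
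$$\Pr\{\text{receiver $k$ accepts }\omega'\}\le\Big(\frac{v_k+\varepsilon}{P+\sigma_k^2-\varepsilon}\Big)^{(m-1)(T-\lceil\sqrt T\rceil)/2}.$$
The exponent is $(1-o(1))n/2$. By (8), the union bound over at most $e^{nc}$ false indices tends to zero.

*The real-valued outputs.* Receiver $k$ sets
$$\xi_{jk}=\sum_{t=0}^{T-1}z_j^t\big(y_{k,t}(\hat\omega_k)-\boldsymbol\mu\big).$$
Because $z_j$ is a cancellation point, there is a filter $G_j$ with
$$\sum_kw_{jk}\big(F(z)+g_k\big)=(1-z/z_j)\,G_j(z).$$
Put $V_{j,t}=\sum_{i=0}^t\widetilde{\mathbf W}_{t-i}G_j[i]$ and $V_{j,-1}=0$. Then $\sum_kw_{jk}E_{k,t}=V_{j,t}-V_{j,t-1}/z_j$.

When all receivers decode $\omega$ correctly, (10) gives the telescoping sum
$$\sum_kw_{jk}\xi_{jk}=\Theta(z_j)+\sum_{t=0}^{T-1}z_j^t\big(V_{j,t}-V_{j,t-1}/z_j\big)=\theta_j+z_j^{T-1}V_{j,T-1}.$$
Unconditionally, each entry of $V_{j,T-1}$ is centered with variance at most $\|G_j\|^2$. Hence
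$$\Pr\big\{\|z_j^{T-1}V_{j,T-1}\|_\infty>e^{-Ts_j}\big\}=O\big(m\,(|z_j|e^{s_j})^{2T}\big)\to0.$$
A union bound over $j$ and $k$ proves (ii). ∎

## 4. From additive shares to private messages

The next lemma uses $K-1$ broadcast symbols to deliver $K$ private symbols.

**Lemma 6.** *Let $a_1,\dots,a_K\in\{0,\dots,q-1\}$, and let $u_1,\dots,u_K\in\mathbb R$ satisfy*
$$\Big|\sum_ku_k-\frac1q\sum_ka_k\Big|\le\frac1{4q}.$$
*Put $L=4Kq$. Define the correction $\tau=(\tau_1,\dots,\tau_{K-1})$ by*
$$\tau_k=\big\lfloor L\cdot\operatorname{frac}(u_k-a_k/q)\big\rfloor\in\{0,\dots,L-1\}.$$
*Then, for each $k\le K$, the symbol $a_k$ can be computed from $u_k$ and $\tau$.*

**Proof.** For $k<K$,
$$u_k-\tau_k/L\equiv a_k/q+\delta_k\pmod1,\qquad0\le\delta_k<1/L.$$
Put $\delta=\sum_k(u_k-a_k/q)$. Then
$$u_K+\sum_{k<K}\tau_k/L\equiv a_K/q+\delta-\sum_{k<K}\delta_k\pmod1.$$
In each case the error is less than $1/(2q)$ in absolute value. Rounding to the nearest multiple of $1/q$ modulo $1$ recovers the symbol. ∎

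**Proposition 7.** *Let $R_0\ge0$, $s>0$ and $r\ge0$. Suppose that filters $F,H$ with $F(0)=0$ and $H(0)=1$ satisfy:*

*(a) $\|F\|^2\le P$;*

*(b) $e^{2(R_0+(K-1)s)}\,\|H(F+g_k)\|^2\le P+\sigma_k^2$ for all $k$;*

*(c) $-e^{-s}$ is a cancellation point of $F$ for some weights;*

*(d) if $r>0$, then $F(e^{-r})+g_1=0$.*

*Then the common rate $R_0$ and the private rates $(s+r,s,\dots,s)$ lie in the capacity region.*

**Proof.** Fix $\eta\in(0,\frac12)$ and a positive integer $\ell$. Apply Lemma 5 with the following parameters:

* $c=(1-\eta)(R_0+(K-1)s)$;
* $z_1=-e^{-s}$, with the weights from (c), and $s_1=(1-\eta)s$;
* $z_2=e^{-r}$, with weights $(1,0,\dots,0)$, and $s_2=(1-\eta)r$.

If $r=0$, omit $z_2$ and everything below that refers to it. Put
$$q=\lfloor e^{(1-2\eta)sT}\rfloor,\qquad q'=\lfloor e^{(1-2\eta)rT}\rfloor,\qquad q_0=\lfloor e^{(1-2\eta)R_0n}\rfloor.$$
For large $T$,
$$e^{-Ts_1}\le\frac1{4q},\qquad e^{-Ts_2}\le\frac1{4q'},\qquad q_0\,(4Kq)^{(K-1)m}\le\lfloor e^{nc}\rfloor.\tag{11}$$

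Use $\ell+1$ blocks with independent codebooks. Each of the first $\ell$ blocks carries fresh data:

* a common message with $q_0$ values;
* a vector $\mathbf a_k\in\{0,\dots,q-1\}^m$ for each receiver $k$;
* a further vector $\mathbf a'\in\{0,\dots,q'-1\}^m$ for receiver 1.

The last block carries fixed dummy data. The real-valued inputs of each block are
$$\theta_1=\frac1q\sum_k\mathbf a_k,\qquad\theta_2=\frac{\mathbf a'}{q'}.$$

After a block, receiver $k$ holds the share $\mathbf u_k=w_{1k}\xi_{1k}$. The transmitter knows all shares by feedback. It computes the correction of Lemma 6 in each of the $m$ coordinates.

The index $\omega$ of the next block encodes these corrections together with that block's fresh common message. This fits by (11). The first block uses a dummy correction.

The input of a block is independent of that block's codebook and noise. Lemma 5 is uniform in the input, so with probability tending to 1 its conclusion (ii) holds in all $\ell+1$ blocks. On that event:

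* every receiver learns all common messages and all corrections;
* receiver $k$ recovers every $\mathbf a_k$, by (11) and Lemma 6;
* receiver 1 recovers every $\mathbf a'$ by rounding $q'\xi_{21}$.

Some deterministic choice of codebooks therefore has vanishing average error probability. The energy bound (i) holds for this choice too. Appending $\lceil C_0m/P\rceil=o(n)$ zero inputs per block enforces the power constraint. Successive blocklengths have ratio tending to 1, so further padding covers all blocklengths.

As $T\to\infty$, the rates tend to $(1-2\eta)\frac{\ell}{\ell+1}$ times the claimed rates. Finally let $\ell\to\infty$ and $\eta\to0$. ∎

## 5. Achievability for Theorem 1

If $Z_1=Z_2$ almost surely, (3) reads $R_0+R_1+R_2\le\frac12\log(1+P/N)$, and a point-to-point code suffices. Assume from now on that $d_1\ne d_2$.

Points of (3) with $R_1,R_2$ positive and distinct are dense in (3). By closure and symmetry, we may assume $R_1>R_2>0$. We construct filters satisfying Proposition 7 with $s=R_2$ and $r=R_1-R_2$.

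By (1), we may take $g_k=(\sqrt N,d_k)$. If $N=0$, the first coordinate of every vector below is zero and is deleted. Put
$$\alpha=e^{R_2},\qquad\beta=e^{R_1-R_2},\qquad\gamma=e^{R_0+R_2}.$$
All three exceed 1. Condition (3) becomes
$$N(\alpha^2\beta^2\gamma^2-1)+Q\le P,\qquad Q:=\max\{d_1^2(\beta^2\gamma^2-1),\ d_2^2(\gamma^2-1)\}>0.\tag{12}$$

**An auxiliary noise coefficient.** Let $d_*$ have the sign of $d_2-d_1$ and satisfy
$$d_*^2(\gamma^2-1)=Q.$$
Since $Q>0$ and $\beta^2\gamma^2-1>\beta^2(\gamma^2-1)$, we have
$$|d_*|\ge|d_2|,\qquad|d_*|>\beta|d_1|.\tag{13}$$
By the choice of sign, either $d_1<d_2\le d_*$ or $d_*\le d_2<d_1$. Hence, for $k=1,2$,
$$d_k=\kappa_kd_1+(1-\kappa_k)d_*,\qquad\text{with }\kappa_1=1,\ \kappa_2\in[0,1).$$

**The filters.** Define
$$A(z)=\frac{1+\alpha z}{1+z/\alpha},\qquad B(z)=\frac{1-\beta z}{1-z/\beta}.\tag{14}$$
These are filters with $A(0)=B(0)=1$. On the unit circle, $|A|=\alpha$ and $|B|=\beta$. Set
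$$H=\frac{d_*-d_1B}{d_*-d_1},\qquad F=(\varphi,\psi)=\Big(\sqrt N\,\frac{AB}H-\sqrt N,\ \ d_1\frac BH-d_1\Big).$$

By the maximum principle, $|B|\le\beta$ on the closed unit disc. By (13), $H$ has no zero there. Thus $1/H$ and $F$ are filters. Also $H(0)=1$ and $F(0)=0$.

**Condition (a).** Put $\Lambda=\|1/H\|^2$. The definitions give
$$\varphi+\sqrt N=\frac{\sqrt NAB}H,\qquad\psi+d_1=\frac{d_1B}H,\qquad\psi+d_*=\frac{d_*}H.$$
Take squared norms, using $\varphi(0)=\psi(0)=0$:
$$\|\varphi\|^2+N=N\alpha^2\beta^2\Lambda,\qquad\|\psi\|^2+d_1^2=d_1^2\beta^2\Lambda,\qquad\|\psi\|^2+d_*^2=d_*^2\Lambda.$$
Subtracting the last two equations yields
$$\Lambda=\frac{d_*^2-d_1^2}{d_*^2-\beta^2d_1^2}\le\gamma^2.$$
The denominator is positive by (13). The inequality is equivalent to $d_1^2(\beta^2\gamma^2-1)\le d_*^2(\gamma^2-1)=Q$, which holds by the definition of $Q$. Therefore
$$\|F\|^2=N(\alpha^2\beta^2\Lambda-1)+d_*^2(\Lambda-1)\le N(\alpha^2\beta^2\gamma^2-1)+Q\le P.$$

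**Condition (b).** Since $d_k-d_1=(1-\kappa_k)(d_*-d_1)$,
$$H(\psi+d_k)=d_1B+(1-\kappa_k)(d_*-d_1B)=d_k+\kappa_kd_1(B-1).$$
The filter $B-1$ vanishes at $0$ and has squared norm $\beta^2-1$. Hence
$$v_k=\|H(F+g_k)\|^2=N\alpha^2\beta^2+d_k^2+\kappa_k^2d_1^2(\beta^2-1).$$
Using $\sigma_k^2=N+d_k^2$, we obtain
$$\gamma^2v_k-\sigma_k^2=N(\alpha^2\beta^2\gamma^2-1)+\Phi(\kappa_k),$$
where
$$\Phi(x)=(\gamma^2-1)\big(xd_1+(1-x)d_*\big)^2+x^2\gamma^2d_1^2(\beta^2-1).$$
The function $\Phi$ is convex. Its endpoint values are $\Phi(0)=Q$ and $\Phi(1)=d_1^2(\beta^2\gamma^2-1)\le Q$. So $\Phi(\kappa_k)\le Q$, and (12) gives $\gamma^2v_k\le P+\sigma_k^2$. This is (b), because $\gamma=e^{R_0+s}$.

**Conditions (c) and (d).** At $z=-1/\alpha=-e^{-s}$ we have $A(z)=0$, so
$$F(z)+g_k=(0,\ \psi(z)+d_k).$$
Since $d_1\ne d_2$, there are real weights with $w_1+w_2=1$ and $w_1d_1+w_2d_2=-\psi(z)$. This gives (c).

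At $z=1/\beta=e^{-r}$ we have $B(z)=0$, so $F(z)+g_1=0$. This gives (d).

By Proposition 7, $(R_0,R_1,R_2)$ lies in the capacity region. Together with Section 2, this proves Theorem 1. ∎

## 6. Proof of Corollary 2

Let $Q$ solve (4), and take $R_0=0$. The rates $R_k=\frac12\log(1+Q/d_k^2)$ meet both constraints in (3) with equality. Any pair with a larger sum has a larger $R_k$ for some $k$, and so violates constraint $k$. This proves the formula for $C_\Sigma$.

(a) If $N=0$, then $Q=P$ and $d_k^2=\sigma_k^2$.

(b) If $N>0$, then (4) gives $e^{2C_\Sigma}=1+(P-Q)/N$ and $Q=|d_1d_2|\sqrt{P/N}+O(1)$. Expanding the logarithm proves the claim.

(c) Here $N=d_1^2=d_2^2=\frac12$. By (4), the least power needed for sum rate $\log x$, where $x>1$, is
$$P_{\rm opt}(x)=\tfrac12(x-1)(x+2).$$
Solving for $x$ gives the stated formula.

By [6], the linear-feedback sum capacity is $\frac12\log(1+P(1+\lambda))$, where $\lambda\in[0,1]$ solves
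$$1+P(1+\lambda)=\big(1+\tfrac P2(1-\lambda^2)\big)^2.$$
If this sum rate equals $\log x$, then $x^2-1=P(1+\lambda)$ and $x-1=\frac P2(1-\lambda^2)$. Dividing gives $1-\lambda=2/(x+1)$. Linear feedback therefore needs power
$$P_{\rm lin}(x)=\tfrac12(x-1)\Big(x+2+\frac1x\Big)>P_{\rm opt}(x).$$
Both functions are strictly increasing, so the claim follows. ∎

The ratio $P_{\rm lin}/P_{\rm opt}$ tends to $4/3$ as the rate tends to zero.

## 7. More than two receivers

### Proof of Theorem 3

The inequality $C_\Sigma\le\frac12\log(1+P/N)$ is the full-cooperation bound of Section 1.1.

For achievability, let $g_0=\sum_kw_kg_k$, with the weights that define $N$. Then $|g_0|^2=N$, and $g_0$ is orthogonal to every $g_k-g_0$. Put $\sigma^2=\max_k\sigma_k^2$, and define $\alpha>1$ by
$$N(\alpha^{2K}-1)+(\sigma^2-N)(\alpha^{2(K-1)}-1)=P.\tag{15}$$

Apply Proposition 7 with $R_0=r=0$, $s=\log\alpha$, $H=1$ and $F=(A-1)g_0$, where $A$ is as in (14). Since $F+g_k=Ag_0+(g_k-g_0)$,
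$$\|F\|^2=N(\alpha^2-1),\qquad\|F+g_k\|^2=N\alpha^2+\sigma_k^2-N.$$
Conditions (a) and (b) follow from (15). Condition (c) holds because $\sum_kw_k(F+g_k)=Ag_0$ vanishes at $-1/\alpha$. Hence $C_\Sigma\ge K\log\alpha$.

Put $y=1+P/N$. Equation (15) gives $\alpha^{2K}\le y$. Using this bound in the second term of (15) gives
$$\alpha^{2K}\ge y-(\sigma^2/N-1)\,y^{1-1/K}.$$
Taking logarithms yields $C_\Sigma\ge\frac12\log y-O(P^{-1/K})$. ∎

### Proof of Theorem 4

Receivers with equal $d_k$ see the same output, so we merge them and their private messages. We may then assume that the $d_k$ are distinct. They are nonzero because $\sigma_k>0$. The converse is the point-to-point feedback converse, applied to each receiver.

For achievability, fix $P'<P$ and rates with $R_0+R_k<\frac12\log(1+P'/\sigma_k^2)$ for all $k\ge1$. Let $M_k\in\{0,\dots,L_k-1\}$, where $L_k=\lfloor e^{nR_k}\rfloor$, for $k=0,\dots,K$.

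*First phase.* For $t=1,\dots,K$, send $X_t=b_t+D_{t-1}$, with $D_0=0$ and the $b_t$ chosen below. Receiver $k$ computes
$$S_k=-(-d_k)^{-K}\sum_{t=1}^K(-d_k)^{t-1}Y_{k,t}=D_K-(-d_k)^{-K}\sum_{t=1}^K(-d_k)^{t-1}b_t.$$
The equality holds because the noise terms telescope. The Vandermonde matrix with nodes $-d_k$ is invertible. So the transmitter can choose the $b_t$, as functions of the messages, to make
$$S_k=D_K+M_k/L_k\qquad\text{for all }k\ge1.$$
The $b_t$ are bounded independently of $n$, so this phase uses $O(1)$ energy.

*Second phase.* Put $L=\prod_{k=1}^KL_k$ and $I=\lfloor LD_K\rfloor\bmod L$. The transmitter knows $I$. For each $k\ge1$,
$$I\equiv\lfloor LS_k\rfloor-M_kL/L_k\pmod L.$$
Receiver $k$ therefore has a list of $L_0L_k$ distinct candidates for $(M_0,I)$, one for each value of $(M_0,M_k)$.

Send $(M_0,I)$ using a codebook of independent codewords, uniform on the sphere of radius $\sqrt{nP'}$ in $\mathbb R^n$. The lists are independent of this codebook.

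Let $\mathbf Y_k$ be receiver $k$'s output in this phase, and fix a small $\varepsilon>0$. By the law of large numbers, with probability tending to 1 the true codeword $\mathbf x$ satisfies
$$\Big|\mathbf x-\frac{P'}{P'+\sigma_k^2}\mathbf Y_k\Big|^2\le nP'\Big(\frac{\sigma_k^2}{P'+\sigma_k^2}+\varepsilon\Big).$$
By (7), any other codeword satisfies this with probability at most
$$\Big(\frac{\sigma_k^2}{P'+\sigma_k^2}+\varepsilon\Big)^{(n-1)/2}.$$

Receiver $k$ tests only the codewords on its list. For small $\varepsilon$, the union bound over these at most $e^{n(R_0+R_k)}$ candidates tends to zero. So some deterministic codebook has vanishing error probability.

The total energy is $nP'+O(1)$, which is at most $(n+K)P$ for large $n$. Letting $P'\uparrow P$ completes the proof. ∎
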